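\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GF}{\operatorname{GF}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hmin}{H_{\min}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\title[Decoupling by a bounded number of unitaries]
{Decoupling by a bounded number of unitaries: an explicit example}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct explicit families of unitaries on $n$ qubits that decouple a subsystem from arbitrary quantum side information, at a rate arbitrarily close to the optimal one, and whose size does not depend on $n$. This answers the question whether decoupling is possible with a short seed. We deduce explicit strong uncertainty relations for a bounded number of bases, explicit highly entangled subspaces of proportional dimension, and explicit embeddings of $\ell_2$ into $\ell_1$.
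\end{abstract}

\maketitle

\section{Introduction}

The decoupling theorem lies behind many coding theorems of quantum information theory. Let $\rho$ be a state of a register $A$ of $n$ qubits and of another system $R$, and let $k=\Hmin(A|R)\in[-n,n]$ be its conditional min-entropy. Write $A=BB'$, where $B$ consists of the first $m$ qubits, and let $\tau_B$ be the maximally mixed state. Unitaries $U_1,\ldots,U_L$ on $A$ {\it decouple} $B$ with error $\eps$ if
 \begin{equation}\label{dec}
\frac1L\sum_{y=1}^L\bigl\|\Tr_{B'}(U_y\rho U_y^*)-\tau_B\otimes\rho_R\bigr\|_1\leq\eps .
 \end{equation}
Any unitary 2-design does this for all $m\leq\frac12(n+k)-O(\log\frac1\eps)$, and the term $\frac12(n+k)$ cannot be improved \cite{DBWR}. Approximate designs \cite{SDTR} and random circuits \cite{BF} can be used as well. For all these families the {\it seed length} $\log L$ is at least of order $n$.

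Whether a much shorter seed suffices was asked by M.~Berta, O.~Fawzi and S.~Wehner \cite{BFW}, already for the weaker problem in which $B$ is measured. For \eqref{dec} itself the question was left open by M.~Berta, O.~Fawzi, V.~Scholz and O.~Szehr \cite{BFSS}. They showed that random unitaries with seed length $O(\log\frac1\eps)$ work when $R$ is absent, and that the spectral method, which handles $R$, needs a seed of order $\min(m,n-k)$. We know of no earlier family that passes this barrier.

Here we show that, for each $\delta>0$, seed length $O_\delta(\log\frac1\eps)$ gives \eqref{dec} for all large $n$, all $R$, all $\rho$ and all $m\leq\frac12(n+k)-\delta n$ (Theorem \ref{main}). The unitaries have circuits of polynomial size. Nothing of this kind is possible for classical extractors, where the seed must grow with $n$ \cite{NZ}. The loss $\delta n$ can be reduced to $O(\log\frac n\eps)$ with a polylogarithmic seed (Theorem \ref{polylog}). We do not obtain a bounded seed and a bounded loss together.

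Our first step resembles a construction of V.~Manuilov \cite{M}. He tensors a fixed family of representations of a free group with the sequence $\sigma_n$ of U.~Haagerup and S.~Thorbj\o rnsen \cite{HT}. Fell's absorption principle then gives norm estimates for all large $n$, and these estimates break down against the contragredient $\bar\sigma_n$, because $\sigma_n\otimes\bar\sigma_n$ has an invariant vector. There is a similar statement about side information. If a fixed small measurement is twisted by Fell's unitary for a large $\sigma_n$, then $R$ can predict the outcome only by holding a copy of $\bar\sigma_n$, that is, by being maximally entangled with $A$. This yields a few random bits from a seed that does not depend on $n$. We need neither the homotopy nor the exactness used in \cite{M}: as in the last proposition of that paper, a spectral gap isolates the invariant vector. A second family, made of orthogonal subalgebras, lets us reinvest these bits on smaller and smaller parts of $A$, in the manner of the block-source extraction of N.~Nisan and D.~Zuckerman \cite{NZ}.

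The result is also of interest when $R$ is absent. It gives explicit versions of the uncertainty relations for boundedly many random bases \cite{FHS} and, to leading order, of the entangled subspaces of \cite{HLW}. It also lowers the dimension in P.~Indyk's explicit embedding of $\ell_2$ into $\ell_1$ \cite{In}.

\section{A family of representations of a free group}

Let $\Gamma$ be the free group on $g_1,\ldots,g_4$ and let $\zeta=e^{2\pi i/2^n}$. Define a representation $\sigma_n$ of $\Gamma$ on $n$ qubits, viewed as $l^2(\mathbb Z/2^n)$, by
 $$
\sigma_n(g_1)|x\rangle=|x+1\rangle,\quad
\sigma_n(g_2)|x\rangle=\zeta^{x}|x\rangle,\quad
\sigma_n(g_3)|x\rangle=\zeta^{x^2}|x\rangle,
 $$
and let $\sigma_n(g_4)$ be the conjugate of $\sigma_n(g_3)$ by the Fourier transform. This is a variant of the quantum Margulis expander of \cite{GE}. We identify $H\otimes\bar H$ with the Hilbert--Schmidt operators on $H$, so that $u\otimes\bar u$ acts as $T\mapsto uTu^*$, and we write $P$ for the projection onto the scalar operators. Put
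 $$
a=\frac12+\frac1{16}\sum_{i=1}^4(g_i+g_i^{-1})\in\mathbb C[\Gamma].
 $$
It is an average of $16$ group elements.

 \begin{prop}\label{gap}
There is an integer $r\geq1$ such that, for all $n$,
 $$
\|(\sigma_n\otimes\bar\sigma_n)(a^r)-P\|\leq\tfrac12 .
 $$
 \end{prop}
 \begin{proof}
The operators $\sigma_n(g_1)$ and $\sigma_n(g_2)$ commute up to a scalar. Conjugation by $\sigma_n(g_3)$ fixes $\sigma_n(g_2)$ and takes $\sigma_n(g_1)$ to $\zeta\sigma_n(g_1g_2^2)$. Likewise, conjugation by $\sigma_n(g_4)$ fixes $\sigma_n(g_1)$ and takes $\sigma_n(g_2)$ to a multiple of $\sigma_n(g_2g_1^{-2})$. So $\sigma_n\otimes\bar\sigma_n$ factors through $\mathbb Z^2\rtimes\Lambda$, where $\Lambda$ is the free subgroup of finite index in $SL_2(\mathbb Z)$ generated by the two elementary matrices with off-diagonal entry $2$.

The pair $(\mathbb Z^2\rtimes\Lambda,\mathbb Z^2)$ has relative property T \cite{Bu}. That is, there is $\alpha>0$ such that, in any unitary representation without nonzero $\mathbb Z^2$-invariant vectors, each unit vector is moved by at least $\alpha$ by some $g_i$. Since $\sigma_n(g_1)$ and $\sigma_n(g_2)$ act irreducibly, this applies to the range of $1-P$. On that range $0\leq(\sigma_n\otimes\bar\sigma_n)(a)\leq1-\alpha^2/16$.
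 \end{proof}

We now fix some terms. All Hilbert spaces are finite-dimensional, logarithms are binary, and $0<\eps\leq\frac12$, $0<\delta\leq1$. The symbol $\E$ denotes a uniform average. Two states are $\eta$-{\it close} if their difference has trace norm at most $\eta$. If the basis of a register is labelled by a field $\GF(2^n)$, its Pauli operators are $X^uZ^v$, where $X^u|x\rangle=|x+u\rangle$, $Z^v|x\rangle=(-1)^{\tr(vx)}|x\rangle$ and $\tr$ is the field trace. Pauli operators whose labels $(u,v)$ lie on one line through the origin commute.

 \begin{dfn}
Let $A$ have $n$ qubits. A state $\rho$ of $AR$ is an $h$-{\it source} if
 $$
\rho\leq2^{2n-h}\,\tau_A\otimes\omega
 $$
for some state $\omega$ of $R$; equivalently, if $n+\Hmin(A|R)\geq h$. An $(h,\eps)$-{\it extractor} with seed length $s$ and output length $b$ is a family of projection-valued measures $(P^y_z)_{z\in\{0,1\}^b}$ on $A$, indexed by $y\in\{0,1\}^s$, such that
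 $$
\E_y\sum\nolimits_z\|\Tr_A(P^y_z\rho)-2^{-b}\rho_R\|_1\leq\eps
 $$
for every $R$ and every $h$-source $\rho$.
 \end{dfn}

Always $h\leq2n$, and a state with trivial $R$ is an $n$-source. The following facts are immediate.
 \begin{enumerate}
 \item[(a)] Unitaries on $A$ and channels on $R$ preserve $h$-sources. A mixture of $h$-sources is an $h$-source, also when the label of the mixture is added to $R$.
 \item[(b)] Moving $b$ qubits from $A$ to $R$ turns an $h$-source into an $(h-2b)$-source.
 \item[(c)] If the joint state of the outcome, the seed and $R$ is $\eta$-close to a state in which the outcome is uniform and independent of the rest, then the error of the extractor is at most $2\eta$.
 \end{enumerate}

A family of unitaries or measurements is {\it explicit} if a deterministic algorithm, given the parameters and the seed, writes down a quantum circuit for it in time polynomial in $n$ and $\log\frac1\eps$. The circuit may use ancillas, which it returns to their initial state. Everything below is built from the unitaries $\sigma_n(g_i)$, arithmetic in $\GF(2^n)$, measurements of Pauli operators and one polynomial-time classical function. So explicitness will be clear in each case.

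The point of the next proposition is that the seed does not depend on $n$.

 \begin{prop}\label{short}
Put $K=20r$. For all $\ell\geq1$ and $n\geq K\ell$ there is an explicit $(2\ell,2^{1-\ell/2})$-extractor on $n$ qubits with seed length $K\ell$ and output length $\ell$.
 \end{prop}
 \begin{proof}
Let $q=16^{r\ell}$ and write $a^{r\ell}=\E_{x\in\GF(q)}\,w_x$ with $w_x\in\Gamma$. Split $A=CA'$, where $C=l^2(\GF(q)^2)$, and let $\sigma$ be our representation on $A'$. For $i\in\GF(q)$ put
 $$
V_i=\sum\nolimits_{x_1,x_2}|x_1,x_2\rangle\langle x_1,x_2|\otimes\sigma(w_{x_1+ix_2}).
 $$
This is Fell's unitary $\delta_g\otimes\xi\mapsto\delta_g\otimes\sigma(g)\xi$ for a finite list of group elements. Let $Q_i$ be the projection of $A\otimes\bar A$ onto the subspace $V_i^*(1\otimes\mathbb B(A'))V_i$. Then $Q_i\geq P$.

If $i\neq j$, the elements $x_1+ix_2$ and $x_1+jx_2$ are independent and uniform. Hence, for traceless $S,T\in\mathbb B(A')$ and the normalized Hilbert--Schmidt products,
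 $$
\langle V_i^*(1\otimes S)V_i,V_j^*(1\otimes T)V_j\rangle
=\langle\E_x\sigma(w_x)^*S\sigma(w_x),\E_x\sigma(w_x)^*T\sigma(w_x)\rangle .
 $$
By Proposition \ref{gap}, $\|(Q_i-P)(Q_j-P)\|\leq4^{-\ell}$. The norm of a sum of projections equals the norm of the matrix of their pairwise products, so
 \begin{equation}\label{Q}
\E_iQ_i\leq P+q^{-1}+4^{-\ell}\leq P+2\cdot4^{-\ell}.
 \end{equation}

Label the basis of $C$ by $\GF(q^2)$ and fix elements $e_1,\ldots,e_\ell$ of this field that are independent over $\GF(2)$. The seed consists of $i\in\GF(q)$ and $u,v\in\GF(q^2)$, which makes $K\ell$ bits. Let $W_p$ be a self-adjoint unitary multiple of $V_i^*(X^{e_pu}Z^{e_pv}\otimes1)V_i$. We measure the commuting operators $W_1,\ldots,W_\ell$. For $\beta\in\{0,1\}^\ell$ put $W^\beta=\prod_pW_p^{\beta_p}$. If $\beta\neq0$, the Pauli label of $W^\beta$ is uniformly distributed. Averaging over all Pauli operators of $C$ projects onto their commutant, so
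 \begin{equation}\label{twirl}
\E_{u,v}\,W^\beta\otimes\overline{W^\beta}=Q_i .
 \end{equation}

Let $\rho$ be a $2\ell$-source. We may assume that $\rho_R$ is invertible. For $T\in\mathbb B(A)$ put $\rho[T]=\Tr_A(T\rho)$. Following \cite{BK,KT}, we let $R$ produce its own copy of $\bar A$. The map
 $$
\Theta:\mathbb B(\bar A)\to\mathbb B(R),\qquad
\Theta(\bar T)=\rho_R^{-1/2}\rho[T^*]\rho_R^{-1/2},
 $$
is unital and completely positive, since its Choi matrix is $\rho_R^{-1/2}\rho\rho_R^{-1/2}$. So $\Xi=\Tr(\rho\,(\id\otimes\Theta)(\cdot))$ is a state on $\mathbb B(A\otimes\bar A)$. For self-adjoint $T$,
 $$
\Xi(T\otimes\bar T)=\|\rho_R^{-1/4}\rho[T]\rho_R^{-1/4}\|_2^2 .
 $$
The normalized partial trace of $P$ is $4^{-n}$, so the source condition gives $\Xi(P)\leq2^{2n-2\ell}4^{-n}=4^{-\ell}$.

For a fixed seed the error of the measurement is
 $$
\E_z\Bigl\|\sum\nolimits_{\beta\neq0}(-1)^{\beta\cdot z}\rho[W^\beta]\Bigr\|_1
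\leq\Bigl(\sum\nolimits_{\beta\neq0}\Xi(W^\beta\otimes\overline{W^\beta})\Bigr)^{1/2}.
 $$
Here we used H\"older's inequality $\|S\|_1\leq\|\rho_R^{-1/4}S\rho_R^{-1/4}\|_2$ and Parseval's identity. By \eqref{Q} and \eqref{twirl}, the mean of the square of the right-hand side is at most $2^\ell\cdot3\cdot4^{-\ell}$.
 \end{proof}

\section{A family of orthogonal subalgebras}

Call two unital $*$-subalgebras of $\mathbb B(A)$ {\it orthogonal} if their traceless parts are orthogonal in the Hilbert--Schmidt sense. The next statement extends, to quantum side information, the uncertainty principle for mutually unbiased bases used in \cite{In,FHS}.

 \begin{prop}\label{half}
Let $\mathcal B_x$, $x\in\{0,1\}^t$, be pairwise orthogonal subalgebras, and let $\mathcal E_x$ be the trace-preserving conditional expectation onto $\mathcal B_x\otimes\mathbb B(R)$. Let $\rho$ and $\omega$ be states with $\rho\leq2^\Delta\tau_A\otimes\omega$. Then there are states $\rho_x\in\mathcal B_x\otimes\mathbb B(R)$ and $\omega_x$ such that
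 $$
\rho_x\leq2^{\Delta/2+t+1}\tau_A\otimes\omega_x,\qquad
\E_x\|\mathcal E_x(\rho)-\rho_x\|_1\leq8\cdot2^{-t/4}.
 $$
 \end{prop}
 \begin{proof}
Let $E_A$ be the normalized partial trace over $A$. Put $\theta=2^{-\Delta/2-t}\leq1$ and
 $$
\eta_x=\max\{\Tr(\mathcal E_x(\rho)T):\ 0\leq T\leq1,\ E_A(T)\leq\theta\}.
 $$
Applying $\mathcal E_x$, we may take the maximizer $T_x$ in $\mathcal B_x\otimes\mathbb B(R)$. Then $\eta_x=\Tr(\rho T_x)$. For $x\neq y$, orthogonality gives $\mathcal E_y(T_x)=1\otimes E_A(T_x)\leq\theta$, so
 $$
E_A(T_yT_xT_y)=E_A(T_y\mathcal E_y(T_x)T_y)\leq\theta^2 .
 $$
It follows that $|\Tr(\rho T_xT_y)|^2\leq\Tr(\rho T_yT_x^2T_y)\leq2^\Delta\theta^2=4^{-t}$. Therefore
 \begin{equation}\label{eta}
(\E_x\eta_x)^2\leq\Tr\bigl(\rho\,(\E_xT_x)^2\bigr)\leq2\cdot2^{-t}.
 \end{equation}

Fix $x$ and put $\varphi=\mathcal E_x(\rho)$. Duality of semidefinite programming gives $Y\geq0$ on $AR$ and $N\geq0$ on $R$ such that
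 $$
\varphi\leq M+Y,\qquad M=\tau_A\otimes N,\qquad\Tr Y+\theta\Tr N=\eta_x .
 $$
We remove $Y$ as in \cite{DR}. The operator $G=M^{1/2}(M+Y)^{-1/2}$, with the inverse taken on the support, is a contraction, and $G\varphi G^*\leq M$. Moreover,
 $$
\Tr\varphi(1-\operatorname{Re}G)\leq\Tr(M+Y)-\Tr M^{1/2}(M+Y)^{1/2}\leq\Tr Y\leq\eta_x .
 $$
So $G$ moves a purification of $\varphi$ by at most $\sqrt{2\eta_x}$, and $\|\varphi-G\varphi G^*\|_1\leq2\sqrt{2\eta_x}$. Add a multiple of $\tau_A\otimes\omega$ to $G\varphi G^*$ to restore the trace, and apply $\mathcal E_x$. The resulting state $\rho_x$ is $6\sqrt{\eta_x}$-close to $\varphi$, and $\rho_x\leq\tau_A\otimes N'$ with $\Tr N'\leq\theta^{-1}+1\leq2\theta^{-1}$. Now use \eqref{eta} and the concavity of the square root.
 \end{proof}

The first consequence is that a small part of $A$, chosen with a short seed, keeps its share of $h$.

 \begin{cor}\label{split}
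Let $c\geq1$ and $t<\lfloor n/2^c\rfloor$. There is an explicit family of unitaries on $n$ qubits, with seed length $ct$, that has the following property. Apply it to an $h$-source, keep the first $\lfloor n/2^c\rfloor$ qubits and add the seed to $R$. The resulting state is $8c\,2^{-t/4}$-close to a $(2^{-c}h-2t-4)$-source.
 \end{cor}
 \begin{proof}
First let $n=2p$ and label the basis by $\GF(2^p)^2$. For $2^t$ values $x\neq1$ in $\GF(2^p)$, permute the basis by the matrix $\left(\begin{smallmatrix}1&x\\x&1\end{smallmatrix}\right)$. This matrix is symmetric, and its square is the nonzero scalar $1+x^2$. So the algebra of the first $p$ qubits is pulled back to the span $\mathcal B_x$ of the operators $X^uZ^v\otimes X^{xu}Z^{xv}$. These algebras are pairwise orthogonal. Proposition \ref{half} with $\Delta=4p-h$ shows that the state we keep is $8\cdot2^{-t/4}$-close to an $(h/2-t-1)$-source.

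If $n$ is odd, set the last qubit aside first. By (a) and (b) we get $h/2-t-2$ instead. Repeat this step $c$ times with independent seeds.
 \end{proof}

The second consequence uses Trevisan's extractor in the following form \cite[Section 5.1]{DPVR}. For $b\leq n$ there is a polynomial-time function $f:\{0,1\}^n\times\{0,1\}^s\to\{0,1\}^b$ with $s=O(\log^3\frac n\eps)$ and the following property. If $X$ is classical, $\Hmin(X|R)\geq b+O(\log\frac n\eps)$, and $Y$ is uniform and independent of $XR$, then the state of $(f(X,Y),Y,R)$ is $\eps$-close to $\tau\otimes\tau\otimes\rho_R$.

 \begin{cor}\label{long}
There is an absolute constant $C_0$ such that, whenever $2b+C_0\log\frac n\eps\leq h\leq2n$, there is an explicit $(h,\eps)$-extractor on $n$ qubits with seed length at most $C_0\log^3\frac n\eps$ and output length $b$.
 \end{cor}
 \begin{proof}
Let $t=\lceil4\log(32/\eps)\rceil$. For large $C_0$ we have $t\leq n$. For $2^t$ values $x\in\GF(2^n)$ let $\mathcal B_x$ be the span of the operators $X^uZ^{xu}$. These algebras are maximal abelian and pairwise orthogonal. Measure in the eigenbasis of $\mathcal B_x$. By Proposition \ref{half} the result is $\eps/4$-close to a state in which the outcome has min-entropy at least $h/2-t-1$ given $x$ and $R$. Apply $f$ with error $\eps/4$ and use (c).
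 \end{proof}

\section{Example of a decoupling family of bounded size}

In Proposition \ref{short} the output is shorter than the seed. But the seed stays independent of every part of $A$ that the measurement does not touch, so it can be used again there, together with the new bits. Corollary \ref{split} supplies such a part.

We shall repeatedly apply a unitary, measure one tensor factor, and continue on the other factor in a way that depends on the outcome. Such a procedure is again a projection-valued measure, and so is any function of its outcomes. In this section the constants may depend on $\delta$, and
 $$
c=\lceil\log(8/\delta)\rceil .
 $$

 \begin{prop}\label{pool}
There is $C_1$ such that, for $b\geq\log\frac1\eps$ and $n\geq(2b)^{C_1}$, there is an explicit $(\delta n,\eps)$-extractor on $n$ qubits with seed length at most $C_1\log\frac1\eps$ and output length $b$.
 \end{prop}
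 \begin{proof}
Let $t_0$ be the least integer with $t_0\geq8K$ and $140c\,2^{-t_0/4}\leq\eps$. Put $t_{j+1}=\lfloor(1+\frac1{4K})t_j\rfloor$, so that $t_{j+1}\geq(1+\frac1{8K})t_j\geq t_j+1$. Let $J$ be the first index with $t_J\geq t_0+b$. Then $t_J=O(b)$ and $J\leq8K\log t_J$. So, for large $C_1$,
 \begin{equation}\label{room}
\delta n2^{-cJ}\geq100Kc\,t_J .
 \end{equation}
Put $n_j=\lfloor n2^{-cj}\rfloor$, $h_0=\delta n$ and $h_{j+1}=2^{-c}h_j-2t_j-4$. For $j\leq J$ we have $2^{cj}h_j\geq\delta n-6\cdot2^{cJ}t_J\geq\delta n/2$. Hence, for $j<J$,
 \begin{equation}\label{left}
h_j-2n_{j+1}\geq\delta n2^{-cj}/4\geq4ct_j .
 \end{equation}

After $j$ steps we hold a string $S_j$ of $4Kct_j$ bits and a register $A_j$ of $n_j$ qubits. A system $R_j$ consists of $R$ and of all bits removed from the string so far. At the start $S_0$ is the seed, $A_0=A$ and $R_0=R$. The next step has three parts.
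 \begin{enumerate}
 \item[(i)] Use $ct_j$ bits of $S_j$ as the seed in Corollary \ref{split}. This splits $A_j$ as $A_{j+1}D_j$. Move these bits from $S_j$ to $R_j$.
 \item[(ii)] Use $2Kct_j$ other bits of $S_j$ to measure $D_j$ as in Proposition \ref{short}, with $\ell=2ct_j$. Keep these bits in the string and append the outcome.
 \item[(iii)] The string now has $(4K+1)ct_j\geq4Kct_{j+1}$ bits. Move the excess to $R_j$.
 \end{enumerate}
By \eqref{room} the registers are large enough for (i) and (ii).

We claim that the state of $S_jA_jR_j$ is $\eta_j$-close to $\tau_{S_j}\otimes\rho^{(j)}$, where $\rho^{(j)}$ is an $h_j$-source and $\eta_j=10c\sum_{i<j}2^{-t_i/4}$. This is true for $j=0$. Each step is a channel, so in the induction we may apply it to $\tau_{S_j}\otimes\rho^{(j)}$ itself.

Fix the bits used in (i). By (a), (b) and \eqref{left}, the register $D_j$ with side information $A_{j+1}R_j$ is a $2\ell$-source. It is independent of the other bits of $S_j$. So, up to an error $2^{1-ct_j}$, the outcome in (ii) is uniform and independent of $S_jA_{j+1}R_j$. Measuring $D_j$ does not change the state of $S_jA_{j+1}R_j$. In that state the bits not used in (i) are uniform and independent of the rest. The rest is $8c\,2^{-t_j/4}$-close to an $h_{j+1}$-source by Corollary \ref{split}. This proves the claim.

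We have $\eta_J\leq70c\,2^{-t_0/4}\leq\eps/2$. At least $4Kc(t_J-t_0)\geq b$ bits of $S_J$ do not come from $S_0$, and we output $b$ of them. Each bit of $S_0$ lies either in $R_J$ or among the other bits of $S_J$. So (c) completes the proof.
 \end{proof}

 \begin{prop}\label{linear}
There are $\gamma\in(0,1)$ and $C_2$ such that, for $n\geq(2\log\frac1\eps)^{C_2}$, there is an explicit $(\delta n,\eps)$-extractor on $n$ qubits with seed length at most $C_2\log\frac1\eps$ and output length $\lfloor\gamma n\rfloor$.
 \end{prop}
 \begin{proof}
Split $A=A_1D$ by Corollary \ref{split}, with $t=\lceil4\log(64c/\eps)\rceil$. For each value of that seed, $D$ with side information $A_1R$ is a $\frac34\delta n$-source by (b). Apply Proposition \ref{pool} to $D$, with $\delta/2$ and $\eps/8$, to get a string $Y$ of $\lceil C_0\log^3(8n/\eps)\rceil$ bits. Up to an error $\eps/8$, this string is uniform and independent of $A_1$, $R$ and both seeds.

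Up to another error $\eps/8$, the register $A_1$ with $R$ and both seeds as side information is a $(2^{-c}\delta n-2t-4)$-source. Measure it as in Corollary \ref{long}, with seed $Y$, error $\eps/8$ and output length $\lfloor\gamma n\rfloor$, where $\gamma=2^{-c-2}\delta$. The conditions on the sizes hold for large $C_2$, because $n\geq2^{C_2}$ and $\log\frac1\eps\leq n^{1/C_2}$. By (c) the total error is less than $\eps$.
 \end{proof}

 \begin{thm}\label{main}
For every $\delta$ there is $C$ with the following property. If $n\geq(2\log\frac1\eps)^C$, then there is an explicit family of $L\leq\eps^{-C}$ unitaries on $n$ qubits such that \eqref{dec} holds for every $R$, every state $\rho$ of $AR$ and every
 $$
m\leq\tfrac12\bigl(n+\Hmin(A|R)\bigr)-\delta n .
 $$
 \end{thm}
 \begin{proof}
We first pass from measurements to unitaries. Let $B$ have $b$ qubits and let $W_z$, $z\in\{0,1\}^{2b}$, be its Pauli operators. Let $(P_z^y)$ be an $(h,\eta)$-extractor on another register $A'$, with output length $2b$. Put
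 \begin{equation}\label{pad}
U_y=\sum\nolimits_zW_z\otimes P^y_z .
 \end{equation}
For a state $\rho$ of $BA'R'$ we have $\Tr_{A'}(U_y\rho U_y^*)=\sum_zW_z\Tr_{A'}(P_z^y\rho)W_z^*$, while $\E_zW_z\rho_{BR'}W_z^*=\tau_B\otimes\rho_{R'}$. So, if $A'$ with side information $BR'$ is an $h$-source, the unitaries \eqref{pad} decouple $B$ from $R'$ with error $\eta$. A circuit for $U_y$ computes $z$ coherently, applies $W_z$ and undoes the computation.

Take $\gamma$ from Proposition \ref{linear} and put $b=\lfloor\gamma\delta n/8\rfloor$. Let $I$ be the largest integer with $Ib\leq(1-\delta/2)n$, so that $I\leq16/(\gamma\delta)$. Let $B_1,\ldots,B_I$ be the first $I$ blocks of $b$ qubits, and let $A_j$ consist of all qubits after $B_j$. It has $n_j\geq\delta n/2$ qubits. For $j=1,\ldots,I$ in turn, apply \eqref{pad} to $B_jA_j$ with a fresh seed. Use for this the $(\delta n_j,\eps/I)$-extractor of Proposition \ref{linear}, with its output cut to $2b$ bits. For large $C$ these extractors exist, and the total seed length is at most $C\log\frac1\eps$.

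Let $h=n+\Hmin(A|R)$ and $1\leq m\leq h/2-\delta n$. Put $j_0=\lceil m/b\rceil$. As $h\leq2n$, we have $j_0\leq I$. Let $j\leq j_0$ and fix the seeds of the earlier rounds. By (a) and (b), the register $A_j$ with side information $B_1\ldots B_jR$ is an $(h-2jb)$-source, and $h-2jb\geq2\delta n-2b\geq\delta n_j$. So round $j$ decouples $B_j$ from $B_1\ldots B_{j-1}R$ with error $\eps/I$. Later rounds do not touch these systems. By the triangle inequality $B_1\ldots B_{j_0}$ is decoupled from $R$ with error $\eps$, and then so are the first $m$ qubits.
 \end{proof}

The seed length is optimal up to the factor $C$: if $m\geq1$ and \eqref{dec} holds for the pure state $U_1^*|0\rangle$, then $L\geq1/\eps$. For the finitely many $n$ not covered by the theorem one can use a 2-design, with the loss $O(\log\frac1\eps)$ in place of $\delta n$.

With a longer seed the same scheme covers all entropies.

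 \begin{thm}\label{polylog}
There is an absolute constant $C$ such that, for all $n$, $m$ and $\eps$, there is an explicit family with $\log L\leq C\log^4\frac n\eps$ for which \eqref{dec} holds whenever
 $$
n+\Hmin(A|R)\geq2m+C\log\tfrac n\eps .
 $$
 \end{thm}
 \begin{proof}
We may assume that $2m+C\log\frac n\eps\leq2n$. Decouple blocks one after another as above, now using Corollary \ref{long} with error $\eps/n$. When $m'$ qubits remain to be decoupled, take a block of $b=\lceil m'/3\rceil$ qubits. By (b) the qubits after this block form an $h'$-source, where
 $$
h'=2(m'-b)+C\log\tfrac n\eps\geq4b-4+C\log\tfrac n\eps .
 $$
If $C\geq2C_0+4$, this suffices to extract $2b$ bits. The number of rounds is at most $n$ and is $O(\log n)$.
 \end{proof}

In view of the two theorems and of \cite{BFSS}, we expect more.

 \begin{conj}
Seed length $O(\log\frac1\eps)$ suffices for \eqref{dec} whenever $m\leq\frac12(n+\Hmin(A|R))-O(\log\frac1\eps)$.
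 \end{conj}

\section{Applications}

\subsection{Uncertainty relations}

Measuring $B$ in \eqref{dec} gives extractors in the sense of \cite{BFW} with the seed lengths of Theorems \ref{main} and \ref{polylog}. Without side information one can go on and measure almost all qubits.

For two mutually unbiased bases the average Shannon entropy of the outcome is at least $n/2$. S.~Wehner and A.~Winter \cite{WW} asked how close to $n$ one can get with a fixed number of bases. Boundedly many random bases give $(1-\delta)n$ \cite{FHS}, whereas the explicit construction in that paper uses a number of bases polynomial in $n$.

 \begin{cor}\label{ur}
For every $\delta$ there is $L$ such that, for all large $n$, there are at most $L$ explicit bases of $n$ qubits for which the average Shannon entropy of the outcome is at least $(1-\delta)n$ in every state.
 \end{cor}
 \begin{proof}
By concavity it is enough to treat pure states. Apply Theorem \ref{main}, with $1/8$ in place of $\delta$, and measure the first $\lceil n/4\rceil$ qubits. Given the seed and the outcome, the other qubits are in a pure state, so we can repeat with a fresh seed. After $j$ rounds we have measured $m\geq(1-(3/4)^j)n$ qubits. The distribution $p_y$ of the outcome, for the total seed $y$, satisfies
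 \begin{equation}\label{flat}
\E_y\sum\nolimits_{x\in\{0,1\}^m}|p_y(x)-2^{-m}|\leq j\eps .
 \end{equation}
By Fannes' inequality its average entropy is at least $(1-j\eps)m-1$. Measuring the remaining qubits does not lower the entropy. Choose $j$ with $(3/4)^j\leq\delta/3$ and put $\eps=\delta/(3j)$.
 \end{proof}

\subsection{Entangled subspaces}

Large random subspaces of a bipartite system contain only highly entangled states \cite{HLW}. Random subspaces also give counterexamples to the additivity of the minimum output entropy, and for that purpose an explicit example was recently found in \cite{SG}. We get nearly maximal entanglement in proportional dimension.

 \begin{cor}
For every $\delta$ there is $\kappa>0$ such that, for all large $d=2^p$, there is an explicit subspace of $\mathbb C^d\otimes\mathbb C^d$ of dimension at least $\kappa d^2$ in which every unit vector has entanglement entropy at least $(1-\delta)\log d$.
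 \end{cor}
 \begin{proof}
Apply Theorem \ref{main} with both parameters equal to $\delta/10$. Adding unused bits, we may assume that the seed length $s$ does not depend on $n$. Let $n=2p-s$ and $m=\lfloor(1/2-\delta/10)n\rfloor$. Take the range of the isometry
 $$
\xi\mapsto2^{-s/2}\sum\nolimits_yU_y\xi\otimes|y\rangle ,
 $$
which has dimension $2^{-s}d^2$. For each unit vector in it, the state of the first $m$ qubits is $\delta/10$-close to $\tau$. By the inequalities of Fannes and of Araki and Lieb, the first $p$ qubits have entropy at least $(1-\delta/10)m-1-(p-m)$. For large $p$ this exceeds $(1-\delta)p$.
 \end{proof}

\subsection{Embeddings of $\ell_2$ into $\ell_1$}

For fixed $\eta>0$, Indyk \cite{In} gave a polynomial-time construction of an embedding of $\ell_2^d$ into $\ell_1^N$ with distortion $1+\eta$ and $N=d^{1+o(1)}$. In the form given in \cite{FHS}, $N=d(\log d)^{O(\log\log d)}$.

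 \begin{cor}
For fixed $\eta\in(0,1)$ there is a linear embedding of $\ell_2^d$ into $\ell_1^N$, computable in deterministic time polynomial in $d$, with distortion at most $1+\eta$ and
 $$
N\leq d\,(\log d)^{O(\log\log\log d)}.
 $$
 \end{cor}
 \begin{proof}
Let $n=\lceil\log d\rceil$ and $\eps=\eta/(20\log n)$. Run the rounds in the proof of Corollary \ref{ur} as long as Theorem \ref{main} applies. There are $j\leq4\log n$ rounds, so the number of seeds is $2^{O(\log n\log\log n)}$. At the end $p=n-m\leq(\log\log n)^{O(1)}$ qubits remain.

Let $U_y$ be the product of the unitaries applied. For a unit vector $\xi$ write $U_y\xi=\sum_x|x\rangle\otimes\xi_{y,x}$, so that $\|\xi_{y,x}\|^2=p_y(x)$. By \eqref{flat} and the Cauchy--Schwarz inequality,
 $$
1-\eta/10\leq\E_y\sum\nolimits_x2^{-m/2}\|\xi_{y,x}\|\leq1 .
 $$
It remains to apply to each $\xi_{y,x}\in\mathbb C^{2^p}$ the embedding of \cite{In} with distortion $1+\eta/2$. This multiplies the dimension by at most $2^{O(p)}$, which is less than $n$ for large $n$.
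 \end{proof}

\end{document}
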